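# Global weak solutions of the compressible Navier–Stokes equations with density-dependent and anisotropic viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the barotropic compressible Navier–Stokes equations, for arbitrary data of finite mass and energy, when the viscous stress is a general bounded coercive linear function of the velocity gradient. The viscosities may depend on the density, may be arbitrarily anisotropic, and need only be measurable in space and time. No smallness condition and no relation between the coefficients is assumed. The adiabatic exponent is any $\gamma>1$ in two dimensions and any $\gamma>9/8$ in three. The effective viscous flux identity of the Lions–Feireisl theory fails in this setting. We replace it by an inequality obtained from correctors that are transported by the flow.

## 1. Introduction

### 1.1 Results

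In dimension $d\in\{2,3\}$ we study
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}\big(\mathbb A(t,x,\rho)\nabla u\big).\tag{1.1}
$$
The divergence of a matrix is taken row by row.

**Domain.** Either $\Omega=\mathbb X=\mathbb T^d$, or $\mathbb X=\mathbb R^d$ and $\Omega\subset\mathbb X$ is an open set with Lebesgue-null boundary, bounded if $d=2$. The choice $\Omega=\mathbb R^3$ is allowed. The velocity space $V(\Omega)$ is $H^1$ on the torus. Otherwise it is the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla u\|_2$, which encodes the no-slip condition. Densities and velocities on $\Omega$ are extended by zero.

**Viscosity.** $\mathbb A(t,x,z)$ is a linear map of $\mathbb R^{d\times d}$, measurable in $(t,x)$ and locally Lipschitz in $z\ge0$. Let $M^\circ$ be the trace-free symmetric part of a matrix $M$. For some $\nu,\Lambda>0$ we assume
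$$
\mathbb AM:M\ge\nu|M^\circ|^2,\qquad |\mathbb A|+(1+z)|\partial_z\mathbb A|\le\Lambda .\tag{V}
$$
We usually write $\mathbb A(z)$. There are two basic examples.

* The Newtonian stress $\mu(\rho)(\nabla u+\nabla u^\top)+\lambda(\rho)\operatorname{div}u\,\mathrm{Id}$, where $\inf\mu>0$, $2\mu+d\lambda\ge0$, and $\mu,\lambda$ are bounded with derivatives $O((1+z)^{-1})$.
* The anisotropic operator $\mu_h(\partial_1^2+\partial_2^2)+\mu_v\partial_3^2+\lambda\nabla\operatorname{div}$, with any $\mu_h,\mu_v>0$ and $\lambda\ge0$.

**Pressure.** We assume $0\le p\in C^1([0,\infty))$ and $\int_0^1p(z)z^{-2}dz<\infty$. For large $z$ we assume that $p$ is $C^2$ and, for some $\gamma>1$,
$$
C^{-1}z^{\gamma-1}\le p'(z)\le Cz^{\gamma-1},\qquad |p''(z)|\le Cz^{\gamma-2}.\tag{P}
$$
This includes $p=az^\gamma$, and $p$ need not be monotone. Put $e(z)=z\int_0^zp(y)y^{-2}dy$.

**Data.** We take $0\le\rho_0\in L^1\cap L^\gamma(\Omega)$ with $\rho_0\not\equiv0$, and $m_0$ vanishing on $\{\rho_0=0\}$, such that
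$$E_0=\int\Big(\frac{|m_0|^2}{2\rho_0}+e(\rho_0)\Big)<\infty.$$

Call $b\in C^1([0,\infty))$ *admissible* if $b'$ has compact support. A *weak solution* is a pair $0\le\rho\in L^\infty(0,\infty;L^1\cap L^\gamma)$, $u\in L^2_{\rm loc}([0,\infty);V(\Omega))$ with the following three properties.

1. The continuity equation holds weakly on $[0,\infty)\times\mathbb X$ with datum $\rho_0$. For admissible $b$, so does
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0,$$
with datum $b(\rho_0)$.
2. The momentum equation holds weakly on $[0,\infty)\times\Omega$ with datum $m_0$.
3. For a.e. $t$,
$$\int\big(\tfrac12\rho|u|^2+e(\rho)\big)(t)+\int_0^t\!\!\int\mathbb A(\rho)\nabla u:\nabla u\le E_0 .$$

**Theorem 1 (Existence).** *Assume (V) and (P), with $\gamma>1$ if $d=2$ and $\gamma>9/8$ if $d=3$. Then (1.1) has a global weak solution for all data as above.*

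**Theorem 2 (Stability).** *Assume (V) and (P) with any $\gamma>1$. Let $(\rho_n,u_n)$ be weak solutions whose data converge to $(\rho_0,m_0)$ in $L^1$ and whose initial energies converge to $E_0$. If $d=3$ and $\gamma\le9/8$, assume also:*

> **(M)** *For every compact interval $I$ of positive times and every $\psi\in C_c^\infty(\Omega)$, there is $\alpha\in(0,1)$ such that $\psi\rho_nu_n$ is bounded in $L^2(I;H^{-1+\alpha})$ for large $n$.*

*Then a subsequence converges weakly to a weak solution with data $(\rho_0,m_0)$, and $\rho_n\to\rho$ strongly in $L^\gamma_{\rm loc}((0,\infty)\times\Omega)$.*

### 1.2 Previous results

*Constant isotropic viscosity.* In three dimensions, existence is due to Lions [L] for $\gamma\ge9/5$ and to Feireisl, Novotný and Petzeltová [FNP] for $\gamma>3/2$. Recently Hong, Peng and Zhu [HPZ] reached $\gamma>4/3$, and Liu and Zhang [LZ] reached $\gamma>9/8$ on $\mathbb R^3$. Liu and Zhang also introduced condition (M). All these proofs use the weak continuity of the effective viscous flux $p(\rho)-(2\mu+\lambda)\operatorname{div}u$.

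*Density-dependent viscosity.* That property is lost when the shear viscosity depends on $\rho$. The introduction of [BVY] discusses this problem, which goes back to [L]. The multidimensional large-data results I know all require special structure.

* Vaigant and Kazhikhov [VK] treat $d=2$ with constant $\mu$ and with $\lambda$ a high power of $\rho$.
* Vasseur and Yu [VY], Li and Xin [LX], and Bresch, Vasseur and Yu [BVY] use the Bresch–Desjardins entropy [BD]. For the Newtonian stress it requires $\lambda=2(\rho\mu'-\mu)$, which no law satisfying (V) obeys.
* Frid, Marroquin and Nariyoshi [FMN] let the viscosities depend on a spatial average of $\rho$.

*Anisotropic viscosity.* Bresch and Jabin [BJ] proved existence on the torus for density-independent coefficients, under a smallness condition on the anisotropy and for large $\gamma$ ($\gamma>2+\sqrt{10}/2$ if $d=3$). Bresch and Burtea treated the system without inertia [BB1]. They also treated the stationary system with $\gamma>3$ and a smallness condition [BB2].

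To my knowledge, Theorem 1 is the first large-data existence theorem for (1.1) with a general nondegenerate density-dependent shear viscosity, and the first with unrestricted anisotropy. Both statements are new for every $\gamma$, and also in two dimensions.

Theorem 1 does not lower the exponent $9/8$. It does not cover degenerate or unbounded viscosities, or stresses nonlinear in $\nabla u$. The energy inequality is asserted only from time zero. The momentum estimate of [LZ] is used only when $d=3$ and $9/8<\gamma\le3/2$; everything else rests on classical tools.

### 1.3 Method

Oscillations of $\rho_n$ evolve according to their correlation with $\operatorname{div}u_n$. To compute this correlation, we would like to test the momentum equation with a solution of the adjoint problem
$$\operatorname{div}\big(\mathbb A(\rho_n)^\top\nabla W_n\big)=\nabla b(\rho_n),$$
as in the oscillating test function method of Murat and Tartar [MT]. But $\nabla W_n$ is not integrable enough, and $\partial_tW_n$ is uncontrolled.

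We solve this problem only approximately, by finitely many terms of a Neumann series. Each term is built from functions of $\rho_n$ by products and Riesz transforms. By Calderón's commutator estimate, these operations preserve bounds on the material derivative. Each partial sum is therefore an admissible test function, and the inertial terms contribute nothing to the correlation. We let $n\to\infty$ first and sum the series afterwards.

The result is the pointwise inequality (5.4), which has a useful sign when $b$ is close to the pressure. We therefore measure oscillations by the defect of the internal energy, as Bresch and Burtea do in [BB1, BB2]. A logarithmic Gronwall argument, in the spirit of [CDL], shows that this defect vanishes.

## 2. Tools

For periodic fields and for fields in $V(\Omega)$, integration by parts gives
$$
\int|(\nabla u)^\circ|^2=\tfrac12\int|\nabla u|^2+\big(\tfrac12-\tfrac1d\big)\int(\operatorname{div}u)^2\ge\tfrac12\int|\nabla u|^2.\tag{2.1}
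$$
We use the Aubin–Lions–Simon lemma [S] freely. For $\varepsilon>0$, $K_\varepsilon$ is spatial convolution with a standard even nonnegative mollifier supported in $B_\varepsilon$, and $K_0=\mathrm{Id}$.

Fix a continuous nonincreasing function $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $T_k(z)=\int_0^z\vartheta(y/k)\,dy$. Then
$$0\le T_k(z)-zT_k'(z)\le T_k(z)\mathbf 1_{z>k}.$$

**Lemma 2.1 (DiPerna–Lions [DL]).** *Let $w\in L^2_tH^1_{\rm loc}$. Let the vector-valued function $f\in L^2_{\rm loc}$ satisfy $\partial_tf+\operatorname{div}(f\otimes w)=g\in L^1_{\rm loc}$. If $\Phi$ is $C^1$ with bounded gradient on a closed convex set containing the range of $f$, then*
$$\partial_t\Phi(f)+\operatorname{div}(\Phi(f)w)=\nabla\Phi(f)\cdot g+\big(\Phi(f)-f\cdot\nabla\Phi(f)\big)\operatorname{div}w .$$

Initial values are included by extending to $t<0$ with $w=0$ and $g=0$. By truncation, the formula also holds for $\Phi(f)=f_1f_2$, provided $f\in L^q_{\rm loc}$ for all $q<\infty$ and $g\in L^r_{\rm loc}$ for some $r>1$.

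**Lemma 2.2 (Commutators).** *On a torus let $R_{jk}=\partial_j\partial_k\Delta^{-1}$, with the zero mode omitted. Let $2<q<\infty$ and $1/r=1/2+1/q$. If $R=R_{jk}$ or $R=K_\varepsilon$, then, uniformly in $\varepsilon$,*
$$\|[w,R]f\|_{W^{1,r}}\le C_q\|w\|_{H^1}\|f\|_{L^q},\qquad [w,R]f=wRf-R(wf).$$

For $R_{jk}$ this is the first commutator estimate of Calderón, Bajšanski–Coifman and Coifman–Meyer [C, BC, CM], in the form used in [L, Chapter 5]. The periodic kernel differs locally from the Euclidean one by a smooth function. For $K_\varepsilon$ it is Friedrichs' lemma, which follows from $\|w-w(\cdot-y)\|_2\le|y|\|\nabla w\|_2$.

**Lemma 2.3.** *Let $m\in L^1\cap L^2_tH^{-1}$ have compact support, and let $z\in L^2_tH^1$ with $|m||z|\in L^1$. Then the duality pairing $\langle m,z\rangle$ equals $\iint m\cdot z$.*

*Proof.* For bounded $z$, mollify and use dominated convergence. In general, truncate the components of $z$. The truncations converge in $L^2H^1$ and are dominated by $|z|$. ∎

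**Lemma 2.4 (Liu–Zhang).** *Let $\gamma>9/8$, $a>0$, and let $J$ be a bounded interval. On $J\times\mathbb R^3$, let $\rho\ge0$, $u\in L^2(J;\dot H^1)$, $P\ge a\rho^\gamma$ and a matrix field $S$ satisfy*
$$\partial_t\rho+\operatorname{div}(\rho u)=g_0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=\operatorname{div}S+g,$$
$$\|\rho+\rho|u|^2+P\|_{L^\infty L^1}+\|\nabla u\|_{L^2}+\|S\|_{L^2}+\|(g_0,g)\|_{L^1}\le C_0 .$$
*Then, for some $\alpha=\alpha(\gamma)\in(0,1)$ and every $I\Subset J$,*
$$\|\rho u\|_{L^2(I;H^{-1+\alpha})}\le C(a,\gamma,C_0,I,J).$$

*Proof.* This is [LZ, Proposition 3.1], stated there with $g_0=0$, $g=0$ and a Newtonian $S$. That proof uses $S$ only through $\|S\|_{L^2}$. It uses the equations in exactly two places, and both tolerate $L^1$ sources. We use the notation of [LZ].

First, §3.1 of [LZ] applies their Proposition 3.2 to mollified space-time tensors $\mathcal A_r,\mathcal E_r$. That proposition allows any $\mathcal E_r\in L^2$ and requires an $L^1$ bound on $\operatorname{Div}(\mathcal A_r-\mathcal E_r)$. The sources add $\zeta\,\eta_r*(g_0,g)$ to this divergence, and this term is bounded in $L^1$.

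Second, Appendix C of [LZ] counts time intervals through the variation of local momentum averages $f_j$. The source adds $\int w_j|g|$ to the bound on $|f_j'|$. Since $\sum_jw_j\le C$, the total added variation is at most $C\|g\|_{L^1}$. It is absorbed by the constant that already bounds the endpoint terms $\sum_jf_j(t_\pm)$. So their Lemma 3.3, and the rest of the proof, are unchanged. ∎

## 3. The approximate system

Fix $\beta>\max\{4,\gamma\}$. For $\varepsilon,\kappa,\delta\in[0,1]$ put
$$p_\delta=p+\delta z^\beta,\qquad e_\delta=e+\frac{\delta z^\beta}{\beta-1},\qquad s_\kappa=\kappa z^{\beta+2}.$$
Consider the system
$$
\begin{aligned}
&\partial_t\rho+\operatorname{div}(\rho v)=-s_\kappa(\rho),\qquad v=K_\varepsilon u,\\
&\partial_t(\rho u)+\operatorname{div}(\rho u\otimes v)+s_\kappa(\rho)u+\nabla K_\varepsilon p_\delta(\rho)=\operatorname{div}(\mathbb A(\rho)\nabla u).
\end{aligned}\tag{3.1}
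$$
Similar damping and mollification appear in [L, BB1].

A *solution on $(0,T)\times\Omega$* is defined as in §1.1, with three changes. The density need not vanish outside $\Omega$. The renormalized equation is
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)v)+(\rho b'(\rho)-b(\rho))\operatorname{div}v=-s_\kappa(\rho)b'(\rho).\tag{3.2}
$$
The energy inequality is
$$
\int_{\mathbb X}\big(\tfrac12\rho|u|^2+e_\delta(\rho)\big)(t)
+\int_0^t\!\!\int_{\mathbb X}\Big(\mathbb A(\rho)\nabla u:\nabla u+s_\kappa(\rho)\big(\tfrac12|u|^2+e_\delta'(\rho)\big)\Big)\le E_{0,\delta},\tag{3.3}
$$
where $E_{0,\delta}$ is the initial energy computed with $e_\delta$. Since $e_\delta'\ge\delta z^{\beta-1}$,
$$
\delta\kappa\iint\rho^{2\beta+1}\le E_{0,\delta}.\tag{3.4}
$$

Let $(\rho_n,u_n)$ be solutions on $(0,T)\times\Omega_n$ with parameters $(\varepsilon_n,\kappa_n,\delta_n)$. Write
$$K_n=K_{\varepsilon_n},\quad v_n=K_nu_n,\quad m_n=\rho_nu_n,\quad P_n=p_{\delta_n}(\rho_n),\quad S_n=\mathbb A(\rho_n)\nabla u_n,\quad s_n=s_{\kappa_n}(\rho_n).$$
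We consider two limits.

* **Case A.** $\varepsilon_n\to0$. The data, the parameters $\kappa,\delta>0$ and the bounded domain or torus $\Omega_n=\Omega$ are fixed. The densities are supported in a fixed bounded set.
* **Case B.** $\varepsilon_n=0$ and $\kappa_n,\delta_n\to0$. The sets $\Omega_n\subset\Omega$ exhaust $\Omega$. The data converge in $L^1(\mathbb X)$ to data as in §1.1, and the initial energies converge to $E_0$. Either $\kappa_n=0$ for all $n$, or
$$
\|s_n\|_{L^{3/2}_{t,x}}\big(1+\|m_n\|_{L^\infty L^{3/2}}\big)\to0.\tag{3.5}
$$

On the torus we assume in both cases that $\int\rho_n(t)$ is bounded below by a positive constant.

**Proposition 3.1.** *In either case, assume (M) for intervals $I\Subset(0,T)$. Then, along a subsequence, $\rho_n\to\rho$ a.e. and $u_n\rightharpoonup u$ in $L^2H^1_{\rm loc}$, where $(\rho,u)$ solves (3.1) with the limiting parameters and data. Condition (M) holds automatically in Case A. It also holds in Case B if $\gamma$ is as in Theorem 1.*

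Sections 4–6 prove this proposition. We write $(\pi,s,\Gamma)$ for the limiting pressure, sink and growth exponent. Thus $(\pi,s,\Gamma)=(p_\delta,s_\kappa,\beta)$ in Case A and $(\pi,s,\Gamma)=(p,0,\gamma)$ in Case B. In both cases $\pi$ satisfies (P) with exponent $\Gamma$.

## 4. First limits and a test function identity

### 4.1 Bounds

The mass is nonincreasing. By (2.1) and (3.3)–(3.5), the following sequences are bounded:
$$\rho_n\ \text{in }L^\infty(L^1\cap L^\Gamma),\qquad \rho_n|u_n|^2\ \text{in }L^\infty L^1,\qquad P_n\ \text{in }L^\infty L^1_{\rm loc},$$
$$\nabla u_n,\ S_n\ \text{in }L^2,\qquad s_n\ \text{in }L^{3/2},\qquad s_nu_n\ \text{in }L^{6/5}.$$
In Case A, $\rho_n$ is also bounded in $L^{2\beta+1}$, so $P_n$ is bounded in $L^2$.

The fields $u_n$ and $v_n$ are bounded in $L^2H^1_{\rm loc}$. On $\mathbb R^d$ this follows from the Sobolev or Poincaré inequality. On the torus, the $L^\Gamma$ bound gives $k$ with $\int\min(\rho_n,k)\ge c>0$. The mean of $u_n(t)$ is then bounded by $C(\|\sqrt{\rho_n}u_n\|_2+\|\nabla u_n\|_2)$. In both cases $\rho_n|v_n|^2$ is bounded in $L^1_{t,x}$.

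We verify the assertions about (M). The momentum is bounded in $L^\infty L^{2\Gamma/(\Gamma+1)}$. If $\Gamma>d/2$, Sobolev embedding gives (M). This covers Case A.

In Case B with $d=3$ and $\gamma>9/8$, choose $a,C_1>0$ with $p(z)+C_1\ge az^\gamma$. Let $0\le\psi\le1$ and $\chi$ be cutoffs in a small ball, with $\chi=1$ near $\operatorname{supp}\psi$. Apply Lemma 2.4 to
$$\big(\psi\rho_n,\ \chi u_n,\ \psi(P_n+C_1),\ \psi S_n\big).$$
The sources are
$$g_0=m_n\cdot\nabla\psi-\psi s_n,\qquad g=\big(m_n\otimes u_n+(P_n+C_1)\mathrm{Id}-S_n\big)\nabla\psi-\psi s_nu_n .$$
They are bounded in $L^1$. A partition of unity gives (M).

### 4.2 Weak limits

Pass to a subsequence such that $\rho_n\rightharpoonup\rho$, $u_n\rightharpoonup u$, the densities generate a Young measure, and $|\nabla u_n|^2$ converges weakly-* to a measure. Let $\Theta\in L^1((0,T)\times\mathbb X)$ be the density of the absolutely continuous part of that measure. Note that $v_n\rightharpoonup u$.

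Let $X$ be a random variable whose law is the Young measure at $(t,x)$, so that $\mathbb EX=\rho$. For a function $\ell$ of the density write
$$\operatorname{Var}\ell=\mathbb E|\ell(X)-\mathbb E\ell(X)|^2=\tfrac12\mathbb E|\ell(X)-\ell(X')|^2,$$
where $X'$ is an independent copy of $X$.

To avoid repeated extractions, we take all further limits in $n$ along a fixed free ultrafilter. Every sequence bounded in $L^r_{\rm loc}$ with $r>1$ then has a weak limit $\overline{f_n}$. Put
$$\operatorname{Cov}(f_n,g_n)=\overline{f_ng_n}-\overline{f_n}\;\overline{g_n},$$
with the scalar product understood for matrices.

The Cauchy–Schwarz inequality holds pointwise for weak limits. In particular, if $f_n$ is bounded in every $L^q_{\rm loc}$ with $q<\infty$, then
$$
\big|\overline{f_n:\nabla u_n}\big|,\ \ \big|\overline{f_n:\nabla v_n}\big|\ \le\ \big(\overline{|f_n|^2}\;\Theta\big)^{1/2}.\tag{4.1}
$$
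To see this, pass to the limit in $2|f_n||\nabla u_n|\le\lambda|f_n|^2+\lambda^{-1}|\nabla u_n|^2$, take absolutely continuous parts, and optimize over rational $\lambda>0$. For $v_n$ use $|\nabla v_n|^2\le K_n|\nabla u_n|^2$.

We identify the inertial terms as in [LZ, §2]. By (3.2), $b(\rho_n)$ is compact in $L^2H^{-1}_{\rm loc}$ for admissible $b$. So $b(\rho_n)u_n$ and $b(\rho_n)v_n$ converge weakly to $\mathbb Eb(X)\,u$. Moreover,
$$\big\|(\rho_n-T_k(\rho_n))(|u_n|+|v_n|)\big\|_{L^1}\le Ck^{(1-\Gamma)/2},\qquad \mathbb ET_k(X)\uparrow\rho .$$
Hence $m_n$ and $\rho_nv_n$ both converge weakly to $m=\rho u$. By convexity, $\rho|u|^2\in L^\infty L^1$.

By (M) and the momentum equation,
$$
\psi m_n\to\psi m\quad\text{in }L^2(I;H^{-1+\alpha/2}).\tag{4.2}
$$
Together with Lemma 2.3, this gives $m_n\otimes v_n\to\rho u\otimes u$ in distributions on $(0,T)\times\Omega$. Since the sequence is bounded in $L^1$, it also converges weakly-* as measures there.

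The limit of the continuity equation is
$$
\partial_t\rho+\operatorname{div}(\rho u)=-\mathbb Es(X),\qquad\rho(0)=\rho_0.\tag{4.3}
$$
In Case B it shows that $\rho=0$, and hence $X=0$, a.e. outside $\Omega$.

### 4.3 Localization

Fix $I\Subset(0,T)$ and small balls $B\Subset B'\Subset\Omega$. Regard $B'$ as a subset of a torus $\mathbb T$. Choose $\psi,\chi\in C_c^\infty(B')$ with $0\le\psi\le1$, with $\psi=1$ near the closure of $B$, and with $\chi=1$ near $\operatorname{supp}\psi$. Put
$$w_n=\chi v_n,\qquad\Sigma_n=S_n-(K_nP_n)\,\mathrm{Id}.$$
We discard finitely many $n$ when necessary. For a matrix field $F$ on $\mathbb T$ put
$$W=\Delta^{-1}\operatorname{div}F,\qquad\mathcal QF=\nabla W.$$
Thus $\mathcal Q$ is the orthogonal projection onto gradients.

**Lemma 4.1.** *On $I\times B'$ suppose that*
$$\partial_tm+\operatorname{div}(m\otimes v)+f=\operatorname{div}\Sigma,\qquad\Sigma=S-P\,\mathrm{Id},$$
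*where $m\in L^\infty L^1$, $\psi m\in L^2H^{-1+\alpha}$, $v\in L^2H^1$, $S\in L^2$, and $|m||v|,f,P\in L^1$. Put $w=\chi v$. On $I\times\mathbb T$ let $F$ satisfy*
$$F\in L^\infty L^q\ \text{ for all }q<\infty,\qquad g:=\partial_tF+\partial_k(w_kF)\in L^2L^r\ \text{ for all }r<2 .$$
*Put $Z=\partial_tW+w\cdot\nabla W$. Then, for $d<q<\infty$ and $1/r=1/2+1/q$,*
$$
\|W\|_{L^\infty W^{1,q}}\le C\|F\|_{L^\infty L^q},\qquad
\|Z\|_{L^2H^{1-d/q}}\le C\big(\|g\|_{L^2L^r}+\|w\|_{L^2H^1}\|F\|_{L^\infty L^q}\big).\tag{4.4}
$$
*If $P\in L^{1+\alpha}$ or $\operatorname{div}W\in L^\infty$, then for every $\varphi\in C_c^\infty(I\times B)$,*
$$
\iint\varphi\,\Sigma:\nabla W=\langle\varphi m,Z\rangle+\iint\big[m\,\partial_t\varphi+(m\otimes v-\Sigma)\nabla\varphi-\varphi f\big]\cdot W.\tag{4.5}
$$

*Proof.* The equation for $F$ gives
$$
Z_i=\Delta^{-1}\partial_jg_{ij}+[w_k,R_{jk}]F_{ij}.\tag{4.6}
$$
Elliptic regularity, Lemma 2.2 and the embedding $W^{1,r}\subset H^{1-d/q}$ give (4.4).

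The field $W^\eta=K_\eta W$ lies in $H^1(I;C^2)$, so $\varphi W^\eta$ is an admissible test function. Put
$$Z^\eta=\partial_tW^\eta+w\cdot\nabla W^\eta=K_\eta Z+[w_k,K_\eta]\partial_kW .$$
Then $Z^\eta\in L^2H^1$ and $|m||Z^\eta|\in L^1$. By Lemma 2.3, identity (4.5) holds for $(W^\eta,Z^\eta)$.

Let $\eta\to0$. By Lemma 2.2, $Z^\eta$ is bounded in $L^2W^{1,r}$ for every $r<2$. Hence $Z^\eta\rightharpoonup Z$ in $L^2H^{1-\alpha}$. Also $W^\eta\to W$ uniformly, and $\nabla W^\eta\to\nabla W$ in every $L^q$ with $q<\infty$. If $\operatorname{div}W$ is bounded, then $\operatorname{div}W^\eta$ converges boundedly a.e. Every term therefore passes to the limit. ∎

**Lemma 4.2.** *On each compact subset of $(0,T)\times\Omega$, the sequence $P_n$ is bounded in $L^{1+\alpha}$ for some $\alpha>0$, and $P_n-\pi(\rho_n)\to0$ in $L^1$.*

*Proof.* Only Case B needs proof. Take $\alpha$ from (M), fix $q>d/\alpha$, and put $\theta=1/q$. The function $b=(1+T_k)^\theta$ is admissible, with
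$$|b|+|zb'|\le2(1+z)^\theta,\qquad|b'|\le1.$$
Apply Lemma 4.1 with $F=\psi b(\rho_n)\mathrm{Id}$ and $\varphi\ge0$. By (3.2),
$$g=\big[\psi(b-\rho_nb')\operatorname{div}u_n+b\,u_n\cdot\nabla\psi\big]\mathrm{Id}-\psi s_nb'\,\mathrm{Id}.$$
Uniformly in $n$ and $k$, the field $F$ is bounded in $L^\infty L^q$ and the bracket is bounded in $L^2L^r$. Since $W^{1,3/2}\subset L^3$, the last term of $g$ contributes to $\langle\varphi m_n,Z\rangle$, through (4.6), at most
$$C\|m_n\|_{L^\infty L^{3/2}}\|s_n\|_{L^{3/2}}.$$
This is bounded by (3.5), and the term is absent if $\kappa_n=0$.

The function $\operatorname{div}W$ equals $\psi b(\rho_n)$ minus its spatial mean, and that mean is bounded. Thus (4.5) gives $\iint\varphi P_nb(\rho_n)\le C$. Letting $k\to\infty$,
$$\iint\varphi P_n(1+\rho_n)^\theta\le C.$$
Since $P_n\le C(1+\rho_n)^\beta$, this bounds $P_n$ locally in $L^{1+\theta/\beta}$. The last assertion follows from
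$$\delta_n\rho_n^\beta\le\delta_nN^\beta+N^{-\theta}P_n\rho_n^\theta$$
by letting $n\to\infty$ and then $N\to\infty$. ∎

## 5. A substitute for the effective viscous flux

We keep the localization of §4.3 and decrease $\alpha$ so that $P_n$ is bounded in $L^{1+\alpha}(I\times B')$.

### 5.1 Slow sequences

Call a sequence $(f_n)$ on $I\times\mathbb T$ *transported* if

* $f_n$ is bounded in $L^\infty L^q$ for every $q<\infty$, and
* $\partial_tf_n+\operatorname{div}(f_nw_n)$ is bounded in $L^2L^r$ for every $r<2$.

Call it *slow* if, for every $q<\infty$, it is a limit of transported sequences in the norm $\sup_n\|\cdot\|_{L^q(I\times\mathbb T)}$. Such a sequence may oscillate in space, but not along particle paths. For matrices the definitions apply to each entry.

**Lemma 5.1.**

1. *Slow sequences form an algebra that is preserved by $R_{jk}$ and by $K_n$.*
2. *Constant sequences in $\bigcap_{q<\infty}L^q(I\times\mathbb T)$ are slow. So are $\psi b(\rho_n)$ for admissible $b$, and $\psi\mathbb A(t,x,\rho_n)$.*
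3. *Slow sequences are relatively compact in $L^2H^{-1}$.*

*Proof.* (1) Let $f_n,\tilde f_n$ be transported, with right-hand sides $g_n,\tilde g_n$. Lemma 2.1 gives
$$\partial_t(f_n\tilde f_n)+\operatorname{div}(f_n\tilde f_nw_n)=f_n\tilde g_n+\tilde f_ng_n-f_n\tilde f_n\operatorname{div}w_n .$$
For $R=R_{jk}$ or $R=K_n$,
$$\partial_tRf_n+\operatorname{div}(w_nRf_n)=Rg_n+\operatorname{div}([w_n,R]f_n).$$
By Hölder's inequality and Lemma 2.2, both right-hand sides are bounded in $L^2L^r$ for all $r<2$. So transported sequences have the stated properties. These pass to slow sequences by continuity.

(2) Smooth constant sequences are transported, and smooth functions are dense in $L^q$. The sequence $\psi b(\rho_n)$ is transported by (3.2). Finally, approximate $\mathbb A$ by finite sums $\sum_i\mathbb A(t,x,z_i)b_i(z)$, where the $b_i$ form a fine smooth partition of unity on $[0,k]$. The error is uniformly small where $\rho_n\le k$. Elsewhere it is bounded, and that set has measure $O(1/k)$.

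(3) For transported sequences this is the Aubin–Lions lemma. Total boundedness is preserved under uniform limits. ∎

Put $\mathcal Cf_n=f_n-\overline{f_n}$. The operators $\mathcal C$ and $\mathcal Q$ preserve slow matrix sequences. They are commuting symmetric projections for the semi-inner product
$$(F,G)=\lim_n\iint_{I\times\mathbb T}F_n:G_n,$$
whose seminorm we denote by $\|\cdot\|$. Let $\mathcal G$ be the space of slow matrix sequences with $G=\mathcal C\mathcal QG$. These are the slow gradients with weak limit zero.

**Lemma 5.2.** *Let $F$ be a slow matrix sequence, let $G\in\mathcal G$, and let $z_n$ be bounded in $L^2(I;H^1(\mathbb T))$. Then, a.e. on $I\times B$,*
$$\operatorname{Cov}(F_n,\nabla z_n)=\overline{\mathcal C\mathcal QF_n:\nabla z_n},\tag{5.1}$$
$$\overline{|G_n^\circ|^2}\ge\tfrac12\overline{|G_n|^2},\tag{5.2}$$
$$\overline{\Sigma_n:G_n}=0.\tag{5.3}$$

*Proof.* Let $\varphi\in C_c^\infty(I\times B)$. The field $N_n=\mathcal C(F_n-\mathcal QF_n)$ is divergence-free, and it tends to zero in $L^2H^{-1}$ by Lemma 5.1. Hence
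$$\iint\varphi N_n:\nabla z_n=-\iint N_n:(z_n\otimes\nabla\varphi)\to0 .$$
This proves (5.1).

Write $G_n=\nabla W_n$ with $W_n$ of mean zero. By Lemma 5.1, $W_n\to0$ in $L^2$. Applying (2.1) to $\varphi W_n$ and passing to the limit gives (5.2).

For (5.3), recall that $\Sigma_n$ is bounded in $L^{1+\alpha}(I\times B)$. By approximation it suffices to treat $G=\mathcal C\mathcal QF$ with $F$ transported. Let $W_n,Z_n$ be the fields of Lemma 4.1.

Since $F_n\to\overline{F_n}$ in $L^2H^{-1}$, the limit $\overline{F_n}$ satisfies the hypotheses of that lemma with velocity $\chi u$. Let $W,Z$ be its associated fields. The Aubin–Lions lemma gives $W_n\to W$ uniformly. Also $w_n\cdot\nabla W_n\to\chi u\cdot\nabla W$ in distributions, so (4.4) gives
$$Z_n\rightharpoonup Z\quad\text{in }L^2H^{1-\alpha/2}.$$

Apply (4.5) to the $n$-th momentum equation, and also to the limit equation
$$\partial_tm+\operatorname{div}(m\otimes u)+\overline{s_nu_n}=\operatorname{div}\overline{\Sigma_n}.$$
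By (4.2), $\langle\varphi m_n,Z_n\rangle\to\langle\varphi m,Z\rangle$. The other terms on the right of (4.5) converge because $W_n$ converges uniformly. Therefore
$$\lim_n\iint\varphi\,\Sigma_n:\nabla W_n=\iint\varphi\,\overline{\Sigma_n}:\nabla W,$$
which is (5.3). ∎

### 5.2 The covariance inequality

**Proposition 5.3.** *We have $\operatorname{Var}\pi\in L^1((0,T)\times\mathbb X)$. For every admissible $b$, a.e. in $(0,T)\times\mathbb X$,*
$$
\operatorname{Cov}\big(b(\rho_n),\operatorname{div}v_n\big)\ \ge\ c_0\operatorname{Var}b-C\operatorname{Var}(\pi-b)-C|\nabla u|^2\operatorname{Var}\mathbb A .\tag{5.4}
$$
*Here $C=C(\nu,d)$. In Case A we take $c_0=0$, and in Case B we take $c_0=\nu/(4\Lambda^2)$.*

*Proof.* Almost everywhere outside $\Omega$ the covariance vanishes, and in Case B so do all the variances. It therefore suffices to work on $I\times B$.

*Step 0: two observations.* Let $f_n$ be slow and let $g_n$ be bounded in $L^{1+\alpha}(I\times B')$. The operator $K_n$ is symmetric, and its commutator with a smooth function has norm $O(\varepsilon_n)$. With Jensen's inequality this gives, on $I\times B$,
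$$\overline{f_nK_ng_n}=\overline{g_nK_nf_n},\qquad\overline{K_ng_n}=\overline{g_n},\qquad\overline{|K_nf_n|^2}\le\overline{|f_n|^2}.$$
By Lemma 4.2, identity (5.3) thus becomes
$$
\overline{S_n:G_n}=\overline{\pi(\rho_n)\,K_n\operatorname{tr}G_n}\qquad(G\in\mathcal G).\tag{5.5}
$$

Next suppose that $\overline{f_n}=0$, that $\ell$ is continuous, and that $\ell(\rho_n)$ is bounded in $L^{1+\alpha}$. Wherever $\operatorname{Var}\ell<\infty$,
$$
\big|\overline{f_n\ell(\rho_n)}\big|\le\big(\overline{|f_n|^2}\operatorname{Var}\ell\big)^{1/2}.\tag{5.6}
$$
For bounded $\ell$, subtract $\mathbb E\ell(X)$ and use Cauchy–Schwarz. In general, truncate the values of $\ell$. This does not increase the variance, and the left-hand sides converge in $L^1$.

*Step 1: the variance of the pressure.* In Case A, $\operatorname{Var}\pi\in L^1$ because $P_n$ is bounded in $L^2$. Consider Case B, where $K_n=\mathrm{Id}$. Put
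$$b_n=\psi b(\rho_n),\qquad G^0_n=\mathcal C\mathcal Q(b_n\mathrm{Id}).$$
Then $\operatorname{tr}G_n^0$ equals $\mathcal Cb_n$ minus its spatial mean. That mean is bounded, and it tends to zero in $L^2(I)$ by Lemma 5.1. Applying (5.1) with $F_n=b_n\mathrm{Id}$ and $\nabla z_n=G_n^0$ gives
$$
\overline{|G_n^0|^2}=\operatorname{Cov}(b_n,\operatorname{tr}G^0_n)=\operatorname{Var}b.\tag{5.7}
$$
By (5.5) and (4.1),
$$\operatorname{Cov}(\pi(\rho_n),b(\rho_n))=\overline{S_n:G^0_n}\le\Lambda(\Theta\operatorname{Var}b)^{1/2}.$$
Take $b=T_k\circ\pi$. Since $T_k$ is nondecreasing and $1$-Lipschitz, the left side is at least $\operatorname{Var}b$. Letting $k\to\infty$ gives $\operatorname{Var}\pi\le\Lambda^2\Theta$. This is a pointwise form of Feireisl's oscillation bound [F].

*Step 2: approximate correctors.* Return to either case and to a general admissible $b$, with $b_n=\psi b(\rho_n)$. Put
$$\mathbb A_n=\psi\mathbb A(\rho_n)+(1-\psi)\nu\,\mathrm{Id}.$$
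By Lemma 5.1, the formula
$$(\mathcal LG)_n=\mathcal C\mathcal Q(\mathbb A_n^\top G_n)$$
defines a linear map of $\mathcal G$ into itself. By (V) and (2.1),
$$(\mathcal LG,G)\ge\tfrac\nu2\|G\|^2,\qquad\|\mathcal LG\|\le\Lambda\|G\|.$$
Hence $1-\tau\mathcal L$ is a strict contraction for $\tau=\nu/(2\Lambda^2)$. Define elements of $\mathcal G$ by
$$Y_n=\mathcal C\mathcal Q\big((K_nb_n)\mathrm{Id}\big),\qquad G^j=\tau\sum_{i=0}^{j-1}(1-\tau\mathcal L)^iY\qquad(j\ge1).$$
Then $\|G^j\|$ is bounded and $\|\mathcal LG^j-Y\|\to0$.

Apply (5.1) to $F_n=\mathbb A_n^\top G^j_n-(K_nb_n)\mathrm{Id}$, for which $\mathcal C\mathcal QF=\mathcal LG^j-Y$. We obtain
$$
\operatorname{Cov}(K_nb_n,\operatorname{div}z_n)=\operatorname{Cov}(\mathbb A_n^\top G^j_n,\nabla z_n)+o(1).\tag{5.8}
$$
Here and below, $o(1)$ tends to zero in $L^1(I\times B)$ as $j\to\infty$. The sequence $z_n$ may depend on $j$, provided $\lim_n\|\nabla z_n\|_{L^2}$ stays bounded.

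*Step 3: three choices of $z_n$.* Put $a_j=\big(\overline{|G^j_n|^2}\big)^{1/2}$.

First take $\nabla z_n=G^j_n$ in (5.8). By (V) and (5.2),
$$
\overline{b_nK_n\operatorname{tr}G^j_n}=\overline{\mathbb A_nG^j_n:G^j_n}+o(1)\ge\tfrac\nu2a_j^2+o(1).\tag{5.9}
$$

Second, take $z_n=\chi u_n$. This gives
$$\operatorname{Cov}(b(\rho_n),\operatorname{div}v_n)=\overline{S_n:G^j_n}-\overline{\mathbb A_n^\top G^j_n}:\nabla u+o(1).$$
Since $\overline{G^j_n}=0$, the second term on the right is at most $a_j|\nabla u|(\operatorname{Var}\mathbb A)^{1/2}$ in absolute value. For the first term use (5.5), write $\pi=b+(\pi-b)$, and apply (5.9) and (5.6). Young's inequality then yields
$$\operatorname{Cov}(b(\rho_n),\operatorname{div}v_n)\ge\tfrac\nu4a_j^2-C\operatorname{Var}(\pi-b)-C|\nabla u|^2\operatorname{Var}\mathbb A+o(1).$$

Third, in Case B, take $\nabla z_n=G_n^0$. By (5.7) and (5.8),
$$\operatorname{Var}b\le\Lambda a_j(\operatorname{Var}b)^{1/2}+o(1),$$
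so $\operatorname{Var}b\le\Lambda^2a_j^2+o(1)$.

In Case A drop the term $\frac\nu4a_j^2$. In Case B bound it below by the last inequality. Letting $j\to\infty$ proves (5.4). ∎

## 6. Strong convergence of the density

In this section "local" refers to compact subsets of $[0,T]\times\mathbb X$. All transport equations include their initial values.

### 6.1 The limit density is renormalized

We follow [F]. By (P), $|z-y|\le C(1+|\pi(z)-\pi(y)|)$. Hence $\operatorname{Var}X:=\mathbb E|X-\rho|^2$ is locally integrable.

Put $t_k=\mathbb ET_k(X)$. The limit of (3.2) is
$$\partial_tt_k+\operatorname{div}(t_ku)=r_k-\mathbb E[s(X)T_k'(X)],$$
where, by (4.1),
$$|r_k|\le C\big(\Theta\;\mathbb E[T_k(X)^2\mathbf 1_{X>k}]\big)^{1/2}.$$

Let $b$ be admissible with $b'=0$ on $[N,\infty)$, and let $k\ge2N$. If $t_k\le N$ and $X>k$, then $T_k(X)\le2(T_k(X)-t_k)$. So on $\{t_k\le N\}$ the last expectation is at most $4\operatorname{Var}X$. It also tends to zero a.e., because $\mathbb EX^2<\infty$ a.e. By dominated convergence, $b'(t_k)r_k\to0$ in $L^1_{\rm loc}$.

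Apply Lemma 2.1 to $b(t_k)$ and let $k\to\infty$. This gives
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=-b'(\rho)\,\mathbb Es(X).\tag{6.1}
$$

### 6.2 The defect

Choose $\pi_*\in C^2([0,\infty))$ with $\pi_*(0)=0$ and $\pi_*'>0$ on $(0,\infty)$, such that $\pi_*'(z)=z$ near zero and $\pi_*'=\pi'$ for large $z$. Then $\pi-\pi_*$ is admissible, so $\operatorname{Var}\pi_*\in L^1_{\rm loc}$.

Define $h$ by $h''=\pi_*'/z$ and $h(0)=h'(0)=0$. Then $zh'-h=\pi_*$, and (P) gives
$$h''\simeq(1+z)^{\Gamma-2},\qquad|h'''|+|\pi_*''|\le Ch''.$$
Since $\Gamma>1$, Taylor's formula gives
$$
h(z|y):=h(z)-h(y)-h'(y)(z-y)\simeq(z-y)^2(1+z+y)^{\Gamma-2}.\tag{6.2}
$$
The defect is
$$D=\mathbb Eh(X)-h(\rho)=\mathbb Eh(X|\rho)\ge0.$$
It vanishes exactly where the Young measure is a Dirac mass.

**Lemma 6.1.** *Almost everywhere,*
$$|\mathbb E\pi_*(X)-\pi_*(\rho)|+|\mathbb Eh'(X)-h'(\rho)|\le CD,\tag{6.3}$$
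$$\operatorname{Var}\mathbb A+\operatorname{Var}(\pi-\pi_*)\le\frac{CD}{1+\rho},\tag{6.4}$$
$$D^2\le C(1+\operatorname{Var}\pi_*),\qquad(1+\rho)D\le C\operatorname{Var}\pi_*+\frac{CD}{1+\rho}.\tag{6.5}$$

*Proof.* For (6.3), expand around $\rho$. The linear terms have mean zero, and the remainders are bounded by $Ch(X|\rho)$.

Both $\ell=\mathbb A$ and $\ell=\pi-\pi_*$ are bounded, with derivative $O((1+z)^{-1})$. Therefore
$$|\ell(z)-\ell(y)|\le\frac{C|z-y|}{1+z+y}.$$
Now (6.2) and $\operatorname{Var}\ell\le\mathbb E|\ell(X)-\ell(\rho)|^2$ give (6.4).

For (6.5), define $y\ge0$ by $\pi_*(y)=\mathbb E\pi_*(X)$. Since $h\simeq\pi_*\simeq z^2(1+z)^{\Gamma-2}$, we have
$$D+\rho^\Gamma\le C(1+y)^\Gamma.$$
If $y<1$, then $D$ and $\rho$ are bounded and (6.5) is immediate. If $y\ge1$, then for all $z\ge0$,
$$|\pi_*(z)-\pi_*(y)|^2\ge c(z-y)^2(1+z+y)^{2\Gamma-2}\ge c(1+y)^\Gamma h(z|y).$$
Moreover $\mathbb Eh(X|y)=D+h(\rho|y)\ge D$. Hence
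$$\operatorname{Var}\pi_*\ge c(1+y)^\Gamma D\ge c\big(D^2+(1+\rho)D\big).\qquad∎$$

**Lemma 6.2.** *The function $D$ belongs to $L^2_{\rm loc}$ and satisfies*
$$\partial_tD+\operatorname{div}(Du)=f\in L^1_{\rm loc},\qquad D(0)=0,\qquad f\le\Psi D,$$
*where $0\le\Psi\in L^1_{\rm loc}$ and $\rho\Psi\in L^1((0,T)\times\mathbb X)$.*

*Proof.* The $L^2$ bound follows from (6.5). Define $h_k$ by $h_k''=\vartheta(z/k)h''$ and $h_k(0)=h_k'(0)=0$, and put $\pi_k=zh_k'-h_k$. Then $\pi_k'=\vartheta(z/k)\pi_*'$, so $\pi_k$ is admissible. The function $h_k$ is the sum of a linear function and an admissible one.

Take the limit of the equation for $h_k(\rho_n)$, and subtract the equation for $h_k(\rho)$ given by (4.3) and (6.1). The initial values cancel, because the initial densities converge strongly. For $D_k=\mathbb Eh_k(X)-h_k(\rho)$ we find $\partial_tD_k+\operatorname{div}(D_ku)=f_k$, where
$$
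f_k=-\operatorname{Cov}(\pi_k(\rho_n),\operatorname{div}v_n)-\big(\mathbb E\pi_k(X)-\pi_k(\rho)\big)\operatorname{div}u-\mathbb E\big[s(X)(h_k'(X)-h_k'(\rho))\big].
$$

As $k\to\infty$ we have $D_k\uparrow D$. The increments of $\pi_k$ and of $\pi_*-\pi_k$ are dominated by those of $\pi_*$. Hence $\operatorname{Var}(\pi_*-\pi_k)\to0$ a.e. and in $L^1_{\rm loc}$. Each of the three terms of $f_k$ converges in $L^1_{\rm loc}$:

* The first is a Cauchy sequence, since (4.1) bounds the difference of two terms by $C(\Theta\operatorname{Var}(\pi_k-\pi_l))^{1/2}$.
* In the second, the coefficient of $\operatorname{div}u$ is dominated by $\mathbb E|\pi_*(X)-\pi_*(\rho)|\le(\operatorname{Var}\pi_*)^{1/2}+CD\in L^2_{\rm loc}$.
* The third occurs only in Case A, where it is dominated by $C(1+\mathbb EX^{2\beta+1})$.

Let $f$ be the limit. Since $s$ and $h'$ are nondecreasing, (6.3) gives
$$-\mathbb E\big[s(X)(h'(X)-h'(\rho))\big]\le-s(\rho)\big(\mathbb Eh'(X)-h'(\rho)\big)\le Cs(\rho)D.$$
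Use (5.4) with $b=\pi_k$, let $k\to\infty$, and apply (6.3) and (6.4). We obtain
$$f\le-c_0\operatorname{Var}\pi_*+C\,\frac{1+|\nabla u|^2}{1+\rho}\,D+C\big(|\nabla u|+s(\rho)\big)D .$$

In Case A take
$$\Psi=C\Big(\frac{1+|\nabla u|^2}{1+\rho}+|\nabla u|+s(\rho)\Big).$$
Then $\rho\Psi\in L^1$, because $\rho\in L^{2\beta+1}$ has bounded support.

In Case B we have $s=0$ and $c_0>0$. For any $\eta>0$,
$$|\nabla u|D\le\eta(1+\rho)D+\frac{|\nabla u|^2D}{\eta(1+\rho)}.$$
For small $\eta$, (6.5) shows that the first term is absorbed by $c_0\operatorname{Var}\pi_*$, up to a multiple of $D/(1+\rho)$. So we may take $\Psi=C(1+|\nabla u|^2)/(1+\rho)$. Then $\rho\Psi\le C(\rho+|\nabla u|^2)\in L^1$. ∎

### 6.3 The defect vanishes

For $0<\lambda<1$ define
$$\omega(y)=\log\frac{1+y/\lambda}{1+y},\qquad\Phi(a,D)=a\,\omega(D/a),\qquad\Phi(0,D)=0 .$$
The function $\omega$ is increasing and concave, with
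$$\omega(0)=0,\qquad\omega\le\log(1/\lambda),\qquad\omega'\le1/\lambda,\qquad y\,\omega'(y)\le1.$$
So $\Phi$ is homogeneous of degree one, and for $a>0$,
$$0\le\Phi_a\le\min\Big\{\log\frac1\lambda,\ \frac D{\lambda a}\Big\},\qquad0\le\Phi_D\le\frac1\lambda,\qquad D\,\Phi_D\le a .$$

Apply Lemma 2.1 to the pair $(a,D)$ with $a=T_k(\rho)+\eta$ and $\eta>0$. By (6.1),
$$\partial_ta+\operatorname{div}(au)=\big(T_k(\rho)-\rho T_k'(\rho)+\eta\big)\operatorname{div}u-T_k'(\rho)\,\mathbb Es(X).$$
The last term is nonpositive. Using the homogeneity of $\Phi$ and Lemma 6.2, we get
$$
\partial_t\Phi+\operatorname{div}(\Phi u)\le(\rho+\eta)\Psi+\Big(\frac D\lambda\mathbf 1_{\rho>k}+\eta\log\frac1\lambda\Big)|\operatorname{div}u|,
$$
with zero initial value.

Let $\eta\to0$ and then $k\to\infty$. Since $D|\operatorname{div}u|\in L^1_{\rm loc}$,
$$\partial_t\Phi(\rho,D)+\operatorname{div}\big(\Phi(\rho,D)u\big)\le\rho\Psi .$$
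The flux is bounded by $\log(1/\lambda)\,\rho|u|\in L^1$, so we may integrate over $\mathbb X$. For a.e. $t$,
$$\int_{\{\rho>0\}}\rho\,\log\frac{1+D/(\lambda\rho)}{1+D/\rho}\,dx\le\|\rho\Psi\|_{L^1}.$$
The right side is independent of $\lambda$. Letting $\lambda\to0$ along a sequence shows that $D=0$ a.e. on $\{\rho>0\}$. On $\{\rho=0\}$ we have $X=0$.

The Young measure is therefore a Dirac mass a.e. Along a subsequence, $\rho_n\to\rho$ a.e.

### 6.4 End of the proof of Proposition 3.1

Equations (4.3) and (6.1) are now the required continuity equations.

Since $\mathbb A(\rho_n)\to\mathbb A(\rho)$ boundedly a.e., we have $S_n\rightharpoonup\mathbb A(\rho)\nabla u$ in $L^2$. By Lemma 4.2 and Vitali's theorem, $K_nP_n\to\pi(\rho)$ in $L^1$ and $\rho_n\to\rho$ in $L^\Gamma$ on compact subsets of $(0,T)\times\Omega$. The convective term was identified in §4.2.

In Case B, $s_nu_n\to0$. In Case A, $\sqrt{s_n}\to\sqrt{s(\rho)}$ strongly in $L^2$. Hence $\sqrt{s_n}\,u_n\rightharpoonup\sqrt{s(\rho)}\,u$ in $L^2$ and $s_nu_n\rightharpoonup s(\rho)u$.

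By the bounds of §4.1, the contribution of times $t<\tau$ to the weak momentum equation tends to zero with $\tau$, uniformly in $n$. The limit equation therefore holds with its initial datum.

Finally, multiply (3.3) by a nonnegative function of time and integrate. The kinetic energy is lower semicontinuous by convexity in $(\rho,m)$. The terms depending only on the density are handled by Fatou's lemma. The remaining terms are weighted squared $L^2$ norms of
$$\big(\operatorname{sym}\mathbb A(\rho_n)\big)^{1/2}\nabla u_n\qquad\text{and}\qquad\sqrt{s_n}\,u_n,$$
which converge weakly to the corresponding expressions in $(\rho,u)$. So the limit satisfies (3.3). ∎

**Proof of Theorem 2.** Weak solutions conserve mass, so on the torus the masses are bounded below for large $n$. Apply Case B with $\kappa_n=\delta_n=0$ and $\Omega_n=\Omega$, and take a diagonal subsequence as $T\to\infty$. ∎

## 7. Proof of Theorem 1

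**Step 1: data.** Let $\Omega_n=\Omega\cap B_n$, or $\Omega_n=\mathbb T^d$ in the periodic case. Choose $0\le\rho_{0n}\in C_c^\infty(\mathbb X)$, positive on the closed unit neighbourhood of $\Omega_n$, with $\rho_{0n}\to\rho_0$ in $L^1\cap L^\gamma$. Choose $u_{0n}\in C_c^\infty(\Omega_n)$ such that
$$\sqrt{\rho_{0n}}\,u_{0n}\to m_0/\sqrt{\rho_0}\quad\text{in }L^2,$$
where the limit is defined as zero on the vacuum. Choose $\delta_n>0$ with $\delta_n\to0$ and $\delta_n\int\rho_{0n}^\beta\to0$. Then $\rho_{0n}u_{0n}\to m_0$ in $L^1$. Since $e(z)\le C(z+z^\gamma)$, the initial energies converge to $E_0$.

**Step 2: positive $\varepsilon,\kappa,\delta$.** Fix $n$, put $\delta=\delta_n$ and $T=n$, and let $\varepsilon,\kappa\in(0,1]$. Take increasing finite-dimensional spaces $V_N\subset C_c^\infty(\Omega_n)$ that contain $u_{0n}$ and have dense union in $V(\Omega_n)$.

For $u\in C([0,\tau];V_N)$, solve the first equation of (3.1) along the characteristics of $v=K_\varepsilon u$. Along them,
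$$\frac{d}{dt}\log\rho=-\operatorname{div}v-\kappa\rho^{\beta+1}.$$
The closed unit neighbourhood of $\Omega_n$ is invariant under the flow. On it, $\rho$ is bounded above and below in terms of $\int\|\operatorname{div}v\|_\infty dt$. The support of $\rho$ does not change.

The Galerkin equations are
$$\int\rho(\partial_tu+v\cdot\nabla u)\cdot\phi+\int\mathbb A(\rho)\nabla u:\nabla\phi=\int p_\delta(\rho)\operatorname{div}K_\varepsilon\phi\qquad(\phi\in V_N).$$
Their mass matrix is invertible, and $\rho$ depends on $u$ in a locally Lipschitz way in the supremum norm. The contraction principle gives a local solution $(\rho_N,u_N)$ with $u_N(0)=u_{0n}$.

Taking $\phi=u_N$ and using $ze_\delta'-e_\delta=p_\delta$ gives (3.3) with equality. By (2.1), this bounds $\nabla u_N$ in $L^2$. It follows in turn that $\rho_N$ is bounded above and below near $\Omega_n$, that $u_N$ is bounded in $L^\infty L^2$, that $v_N$ is bounded in $L^\infty C^2$, and that $\rho_N$ is uniformly Lipschitz in $(t,x)$. These bounds are independent of $N$, and the solution extends to $[0,T]$.

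Along a subsequence, $\rho_N$ converges uniformly. For fixed $\phi\in\bigcup_N V_N$, the functions $\int\rho_Nu_N\cdot\phi$ are bounded in $H^1(0,T)$ for large $N$. Hence $\rho_Nu_N$, and with it $u_N$, converges in $C_{\rm weak}([0,T];L^2(\Omega_n))$. With the $L^2H^1$ bound, this gives strong convergence of $u_N$ in $L^2_{t,x}$. The limit solves (3.1) and satisfies (3.3). It satisfies (3.2) because its density is Lipschitz.

**Step 3: $\varepsilon\to0$.** Since $\frac32(\beta+2)\le2\beta+1$, inequalities (3.3) and (3.4) give
$$\|s_\kappa(\rho)\|_{L^1}+\|s_\kappa(\rho)\|_{L^{3/2}}\le C_n\kappa^{1/3},\qquad\|\rho u\|_{L^\infty L^{3/2}}\le C_n,$$
with $C_n$ independent of $\varepsilon$ and $\kappa$. Fix $\kappa=\kappa_n\le1/n$ so small that the product in (3.5) is at most $1/n$, and at most half of the mass is lost on $(0,n)$.

Case A of Proposition 3.1, on the domain $\Omega_n$, now gives a solution $(\rho_n,u_n)$ on $(0,n)\times\Omega_n$ with parameters $(0,\kappa_n,\delta_n)$. It obeys the same bounds.

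**Step 4: $n\to\infty$.** On each interval $(0,T)$, the sequence $(\rho_n,u_n)_{n>T}$ satisfies the hypotheses of Case B. Condition (M) holds by the assumption on $\gamma$. Proposition 3.1 and a diagonal argument in $T$ give a global weak solution of (1.1) with data $(\rho_0,m_0)$. ∎
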